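\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem-non}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cF}{\mathcal F}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{Complex hyperbolic hypergeometric groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study monodromy groups of hypergeometric equations with rational parameters which are defined over an imaginary quadratic field and preserve a Hermitian form of signature $(n,1)$. We show that, over all such fields and all $n$, only finitely many of them are lattices in $U(n,1)$. This is the unitary counterpart of a conjecture of Fuchs, Meiri and Sarnak. The obstruction is an invariant theta series of negative weight.
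\end{abstract}

\tableofcontents

\section{Introduction}

By a theorem of Levelt, the monodromy group of an irreducible hypergeometric equation of type ${}_{n+1}F_n$ is the group $H(P,Q)$ generated by the companion matrices of two coprime monic polynomials $P,Q$ of degree $n+1$. Beukers and Heckman \cite{BH} determined its Zariski closure and, for real parameters, the signature of its invariant Hermitian form. If the group is integral, one asks whether it has finite index in the integral points of its Zariski closure. It is called \emph{thin} if it does not, see Sarnak's survey \cite{Sa}. In the symplectic case both possibilities occur \cite{BT,SV}, and there are arithmetic examples of arbitrarily large degree.

Groups of real rank one are expected to behave differently. Fuchs, Meiri and Sarnak \cite{FMS} studied the groups defined over $\Z$ which lie in $O(n,1)$. They proved thinness for several infinite families and conjectured it with finitely many exceptions \cite[Conjecture 2]{FMS}. The other series of rank one groups in which hypergeometric groups live is $U(n,1)$, where integrality means that $P$ and $Q$ are defined over an imaginary quadratic field. In low dimension hypergeometric groups are an important source of lattices in $PU(n,1)$: for $n=1$ they give the triangle groups, and for $n=2$ see Parker \cite{Pa}. The method of \cite{FMS} rests on the theorems of Vinberg and Nikulin on real reflection groups and does not apply to $U(n,1)$. To our knowledge the finiteness question has remained open there. We answer it in this paper.

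A \emph{pair over $K$} consists of coprime monic polynomials $P,Q\in K[X]$ of equal degree $n+1$ whose roots are roots of unity. We call it \emph{hyperbolic} if the invariant form has signature $(n,1)$ up to sign, with $n\geq1$.

\begin{theorem-non}[Theorem \ref{thm:main} below]
Among all hyperbolic pairs over all imaginary quadratic fields, there are only finitely many for which $H(P,Q)$ is a lattice in $U(n,1)$.
\end{theorem-non}

Every other such group has infinite index in the integral unitary group. It is therefore thin whenever its Zariski closure contains $SL_{n+1}$.

The proof has three steps. In section \ref{sec:finite} we show that almost every hyperbolic pair comes from a pair $(P_0,Q_0)$ with finite monodromy:
\begin{equation}\label{eq:split}
\frac PQ=\frac{(X-a)^2}{(X-b)^2}\cdot\frac{P_0}{Q_0},\qquad a\neq b\text{ roots of unity in }K .
\end{equation}
Over $\Q$ this reduction is in \cite[Section 2]{FMS}, where it follows from the symmetry of the roots under complex conjugation. Without that symmetry we use an $L^2$-estimate in the manner of Bell and Bober \cite{BeBo}, followed by equidistribution. From \eqref{eq:split} we obtain a group $\widetilde H$ with two generators, each fixing a cusp, which has $H(P,Q)$ as a direct summand. Section \ref{sec:theta} contains the central construction.

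\begin{theorem-non}[Theorem \ref{thm:cert} below]
The group $\widetilde H$ has a non-zero holomorphic automorphic function of weight at most $7-\frac18\deg P_0$.
\end{theorem-non}

A lattice has no such function of negative weight. In section \ref{sec:main} we show that the obstruction survives the passage to the direct summand.

Our series are modelled on the theta lifts from $U(1)$ with which Kazhdan \cite{Ka} and Shimura \cite{Sh} produced first cohomology of ball quotients. As for the Maass lift \cite{EZ}, invariance is checked on a Jacobi group and on one involution. The point used here is that this check remains valid in negative weight when the theta function has a zero of high order. The proof does not give an explicit bound for $n$. It also says nothing about the orthogonal conjecture itself, or about coefficient fields of higher degree.

We fix some notation. Let $K\subset\C$ be an imaginary quadratic field with discriminant $-D$, ring of integers $\cO$ and unit group $\mu_K$. Put $\kappa=2\pi/\sqrt D$, so that
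\begin{equation}\label{eq:one}
e^{\kappa(y-\bar y)}=1\qquad(y\in\cO).
\end{equation}
Hermitian forms are linear in the first argument. For a positive definite Hermitian space $W$ let $V=\C\rho'\oplus W\oplus\C\rho$, where $\rho,\rho'$ are isotropic, orthogonal to $W$, and $\la\rho,\rho'\ra=-1$. We write $(\xi,z,\eta)$ for $\xi\rho'+z+\eta\rho$. The cone $\Omega$ of negative vectors is given by $2\re(\eta\bar\xi)>|z|^2$. We use the isometries
\begin{gather*}
J(\xi,z,\eta)=(\eta,z,\xi),\qquad \Delta(u,U)(\xi,z,\eta)=(u\xi,Uz,u\eta),\\
T(w,t)(\xi,z,\eta)=(\xi,\;z+\xi w,\;\eta+\la z,w\ra+t\xi),
\end{gather*}
where $|u|=1$, $U\in U(W)$, $w\in W$ and $t+\bar t=|w|^2$. A holomorphic function on $\Omega$ has \emph{weight} $k$ if it is homogeneous of degree $-k$. It is \emph{automorphic} for a subgroup of $U(V)$ if its translates span a finite-dimensional space with an invariant positive definite Hermitian form.

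\section{A guiding example}

We first describe the construction for one family, where no auxiliary choices are needed. Let $\zeta=e^{\pi i/3}$, $K=\Q(\zeta)$ and
\[
P=(X-1)^2(X^r-c),\qquad Q=(X-\zeta)^2(X^r-\zeta c),\qquad c\in\mu_K\setminus\{\zeta^r,\zeta^{-1}\}.
\]

\begin{theorem}
For $r\geq8$ the group $H(P,Q)$ is not a lattice in $U(r+1,1)$.
\end{theorem}

\begin{proof}
Let $W=\C^r$. The group is generated by
\[
\Delta(1,A_0)\,T(-\zeta e_1,\zeta)\qquad\text{and}\qquad\Delta(\zeta,B_0)\,J\,T(-\zeta e_1,\bar\zeta)\,J,
\]
where $A_0,B_0$ are monomial matrices over $\cO$ (see Proposition \ref{prop:model} for the general case). The Weierstrass function $\sigma$ of the lattice $\cO$ satisfies $\sigma(\zeta z)=\zeta\sigma(z)$ and
$\sigma(z+w)=(-1)^{|w|^2}e^{\kappa(z\bar w+|w|^2/2)}\sigma(z)$ for $w\in\cO$. Put
\[
g(\xi,z,\eta)=\xi^{r-7}\sum_{0\neq x\in\cO}x^{6-r}\prod_{i=1}^r\sigma(xz_i/\xi)\;e^{-\kappa|x|^2\eta/\xi}.
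\]
This function has weight $7-r$. It is non-zero because the six terms with $|x|=1$ are equal. The two maps $\Delta$ multiply it by roots of unity, and the two maps $T$ fix each term.

Now expand $g$ in powers of $z$. Only degrees $p\geq r$ occur. The coefficients in degree $p$ are multiples of $\xi^{-l}\sum_x x^{l-1}e^{-\kappa|x|^2\eta/\xi}$ with $l=7-r+p\geq7$. These are Hecke's theta series of \emph{positive} weight $l$, and they are fixed by $J$ (see Lemma \ref{lem:rules}). So $g$ is automorphic. For $r\geq8$ its weight is negative, which is impossible for a lattice (see Lemma \ref{lem:vanish}).
\end{proof}

\section{Hyperbolic pairs and finite groups}\label{sec:finite}

\subsection{Step functions}

We need two results from \cite{BH}. First, $H(P,Q)$ is irreducible. Conversely, if $A,B$ generate an irreducible group and $A-B$ has rank one, then their characteristic polynomials are coprime and $(A,B)$ is conjugate to the pair of companion matrices \cite[Proposition 3.3, Theorem 3.5]{BH}.

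Second, identify the unit circle with $\T=\R/\Z$. Let $F:\T\to\Z$ be a step function whose divisor of jumps $\mu$ is the divisor of $P/Q$, and break each jump into unit steps. Then $H(P,Q)$ preserves a non-degenerate Hermitian form, unique up to a real scalar. The two entries of its signature count the upward steps that start at even and at odd levels \cite[Theorems 4.3 and 4.5]{BH}.

In particular the form is definite exactly when $F$ takes two consecutive values. We then call the pair \emph{interlacing}. For a hyperbolic pair we normalize $F$ so that the only upward step from an odd level goes from $1$ to $2$. Then $0\leq F\leq3$, the set $I=\{F\geq2\}$ is an arc, and
\begin{equation}\label{eq:arc}
F-2\cdot\mathbf 1_I\in\{0,1\}.
\end{equation}

Let $\chi$ be the quadratic character of $K$. For $d\geq1$ define divisors on $\T$ by
\[
\delta_d=\sum_{j\bmod d}[j/d],\qquad \nu_d=\sum_{j\bmod dD}\chi(j)\,[j/dD].
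\]
They are the pull-backs of $\delta_1,\nu_1$ under multiplication by $d$, and they are Galois invariant over $K$.

\begin{lemma}\label{lem:terms}
For a hyperbolic pair over $K$ we have $2\mu=\sum_d(u_d\delta_d+v_d\nu_d)$ with integers $u_d,v_d$, and $\sum_d(|u_d|+|v_d|)$ is bounded by an absolute constant. So is $D$, unless the pair is defined over $\Q$.
\end{lemma}

\begin{proof}
The points of exact order $M$ form one Galois orbit if $D\nmid M$, and two orbits, distinguished by $\chi$, if $D\mid M$. M\"obius inversion gives the expression for $2\mu$. By the evaluation of the Gauss sum, the Fourier coefficients of $\mu$ satisfy, for $m\geq1$,
\[
\frac{2\hat\mu(m)}m=x_m+\sqrt{-D}\,y_m,\qquad x_m=\sum_{d\mid m}\frac dm\,u_d,\qquad y_m=\sum_{d\mid m}\frac dm\,\chi(m/d)\,v_d .
\]
Parseval's identity for $F$ gives $\sum_m(x_m^2+Dy_m^2)\leq C$ with an absolute constant $C$. If $d$ is minimal with $v_d\neq0$, then $y_d=v_d$, and so $D\leq C$. If all $v_d$ vanish, the pair is rational.

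Let $S$ be the support of $(v_d)$ and $s=|S|$. By inversion $|v_d|\leq\sum_{m\mid d}(m/d)|y_m|$. The Cauchy--Schwarz inequality yields
\[
s^2\leq\Big(\sum_d|v_d|\Big)^2\leq 2C\sum_{d,d'\in S}\frac{\gcd(d,d')^2}{dd'}\leq2Cs\big((1+\log s)^2+1\big).
\]
For the last inequality, fix $d$. The summand is $1/pq$, where $p/q=d'/d$ runs through $s$ distinct reduced fractions. Those with $p,q\leq s$ contribute at most $(1+\log s)^2$, and the others at most $1$. Thus $s$ and $\sum|v_d|$ are bounded. The same argument applies to $(u_d)$.
\end{proof}

We regard rational pairs as pairs over $\Q(i)$. Then only finitely many fields occur, and there are finitely many hyperbolic pairs of each degree.

\subsection{Reduction to an interlacing pair}

\begin{proposition}\label{prop:split}
All but finitely many hyperbolic pairs have the form \eqref{eq:split}, where $(P_0,Q_0)$ is an interlacing pair over $K$.
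\end{proposition}

\begin{proof}
Take an infinite sequence of distinct hyperbolic pairs. We pass freely to subsequences and show that \eqref{eq:split} holds eventually. By Lemma \ref{lem:terms} we may assume that $K$ is fixed and
\[
F(x)=c+\sum_i\phi_i(d_ix).
\]
Here the $\phi_i$ are finitely many fixed piecewise linear functions, each with mean zero, constant slope and Galois invariant divisor of jumps. The positive integers $d_i$ and the constant $c\in[0,3]$ vary.

Write $d_i=p_i+l_i\cdot\mathbf m$ with fixed $p_i\in\Z$, $l_i\in\Z^s$ and variable $\mathbf m\in\Z^s$, where $s$ is minimal over all subsequences. Then $|l\cdot\mathbf m|\to\infty$ for each non-zero $l\in\Z^s$, since otherwise $s$ could be lowered. So the curves $x\mapsto(x,\mathbf mx)$ become equidistributed in $\T\times\T^s$. We may assume that $c\to c_\infty$ and that $I$ converges to an arc $I_\infty$, possibly empty or full. Put
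\[
G(x,y)=c_\infty+\sum_i\phi_i(p_ix+l_i\cdot y)-2\cdot\mathbf 1_{I_\infty}(x).
\]
This function is continuous outside a finite union $\Sigma$ of translated subtori of codimension one, in which we include the fibres over the limits of the endpoints of $I$. By \eqref{eq:arc} and equidistribution, $G$ takes only the values $0,1$ outside $\Sigma$. Each of our curves meets $\Sigma$ in a finite set. Hence $F-2\cdot\mathbf 1_{I_\infty}$ has oscillation at most one. As $F$ itself does not, $I_\infty$ has two distinct endpoints $a,b$. It remains to show that $a,b\in K$.

Write $G=M(x)+U(x,y)$, where $U$ collects the terms with $l_i\neq0$. The function $U$ does not vanish almost everywhere, because the pairs are distinct. Moreover $U(x,\cdot)$ has mean zero and depends continuously on $x$ in $L^1(\T^s)$. Thus $0\leq M\leq1$. If $M$ jumps at $x_0$, then both functions $M(x_0^\pm)+U(x_0,\cdot)$ take values in $\{0,1\}$. So $M$ jumps from $0$ to $1$ or from $1$ to $0$.

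The slope of $M$ is constant. If it is non-zero, then $0\leq M\leq1$ forces all jumps to have the same sign. If it is zero, there are no jumps, for otherwise $M\in\{0,1\}$ and $U=0$. Hence the divisor of jumps $\mu_M$ is, up to sign, a sum of distinct points.

The divisor $\mu_M+2[a]-2[b]$ comes from the terms with $l_i=0$, so it is supported on roots of unity and Galois invariant. If $\mu_M\geq0$, then $a$ is its only point of multiplicity at least $2$, and $b$ is its only point of negative multiplicity. So $a,b\in K$. The case $\mu_M\leq0$ is symmetric.
\end{proof}

\subsection{A model with two cusps}

From now on we fix a hyperbolic pair of the form \eqref{eq:split} with $n\geq2$. Put $r=\deg P_0\geq n-1$ and $\eps=b/a$. Let $A_0,B_0$ be the companion matrices of $P_0,Q_0$, acting on $W=\C^r$. They generate a discrete group which preserves a positive definite form, hence a finite group. So $s_0=A_0^{-1}B_0$ is a reflection with an eigenvalue $\lambda\in\mu_K\setminus\{1\}$.

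Let $N=2,3,2,1$ according as $\lambda$ has order $2,3,4,6$, and put $\gamma=N/(1-\lambda)$. Then $\gamma\in\cO$, $\gamma+\bar\gamma=N$ and $\bar\gamma=-\lambda\gamma$. The number $\gamma$ is a unit unless $\lambda$ has order $3$ or $4$. For a root $\alpha$ of $s_0$ with $|\alpha|^2=N$ we have $s_0z=z-\gamma^{-1}\la z,\alpha\ra\alpha$. Put $\alpha_j=A_0^j\alpha$. The determinant formula for a perturbation of rank one reads
\begin{equation}\label{eq:det}
\gamma\,\frac{\det(1-tB_0)}{\det(1-tA_0)}=\gamma+\sum_{j\geq1}\la\alpha_j,\alpha\ra t^j .
\end{equation}
Hence $\Lambda=\sum_j\cO\alpha_j$ satisfies $\la\Lambda,\Lambda\ra\subset\gamma\cO$. It is stable under $A_0$ and $B_0$, and it is a lattice in $W$.

\begin{lemma}\label{lem:blocks}
The lattice $\Lambda$ is an orthogonal sum of blocks $\Lambda_0\ni\alpha,\Lambda_1,\dots,\Lambda_{d-1}$ of rank $r_0=r/d$, which $A_0$ permutes cyclically. If $r_0\geq5$, then $\lambda=-1$. If $r_0\geq9$, then $\Lambda_0$ embeds isometrically in a standard lattice $\cO^M$ so that no coordinate vanishes on it.
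\end{lemma}

\begin{proof}
Join $\alpha_i$ and $\alpha_j$ if they are not orthogonal. The blocks are spanned by the connected components of this graph. The reflections with roots $\alpha_{dj}$ generate an irreducible finite group of rank $r_0$. By the classification of Shephard and Todd \cite{ST}, such a group is not generated by reflections of order greater than two if $r_0\geq5$. If $r_0\geq9$, it is $S_{r_0+1}$ or $G(m,p,r_0)$.

In the latter case the diagonal reflections have smaller conjugacy classes than the others. Since $A_0^d$ permutes the generators transitively, none of them is diagonal. So for $r_0\geq9$ each $\alpha_{dj}$ has the form $ue_i+u'e_l$ with $|u|=|u'|=1$ and orthonormal vectors $e_i$. The inner products of these roots lie in $\cO$, and their graph is connected. It follows that any two non-zero coefficients of the same $e_i$ differ by a unit. Now rescale the $e_i$.
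\end{proof}

Let $\widetilde H\subset U(V)$ be generated by
\[
\widetilde A=\Delta(a,A_0)\,T\big((\bar\eps-1)\alpha,\,|1-\eps|^2\gamma\big),\qquad
\widetilde B=\Delta(b,B_0)\,J\,T\big(-\alpha/\bar\gamma,\,1/\gamma\big)\,J ,
\]
and put
\[
v=\rho'+\alpha+(1-\eps)\bar\gamma\rho,\qquad s(Z)=Z-\eps\gamma^{-1}\la Z,v\ra v .
\]

\begin{proposition}\label{prop:model}
We have $\widetilde B=\widetilde As$. There is an invariant orthogonal decomposition $V=V'\oplus V''$ with $V''$ positive definite, such that $\widetilde H$ acts on $V'$ as $H(P,Q)$. Moreover $v\in V'$ and $V=V'+\C\rho+\C\rho'$.
\end{proposition}

\begin{proof}
Let $T$ be the second factor of $\widetilde A$. Then $Tv=\rho'+\bar\eps\alpha+(1-\bar\eps)\gamma\rho$. It follows that $Ts$ is given by
\[
\rho'\mapsto\eps\rho',\qquad z\mapsto s_0z-\eps\gamma^{-1}\la z,\alpha\ra\rho',\qquad\rho\mapsto\eps\rho+\gamma^{-1}\alpha+\eps\gamma^{-1}\rho' .
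\]
This map is $\Delta(\eps,s_0)JT(-\alpha/\bar\gamma,1/\gamma)J$, which proves the first claim.

The characteristic polynomials of $\widetilde A$ and $\widetilde B$ are $(X-a)^2P_0$ and $(X-b)^2Q_0$. Since $s-1$ has rank one, $\widetilde A$ and $\widetilde B$ differ on exactly one composition factor of $V$. There the quotient of their characteristic polynomials is $P/Q$, so this factor is $H(P,Q)$.

If there were an invariant isotropic line, every composition factor would have a definite invariant form. So there is none, all invariant subspaces are non-degenerate, and we get the decomposition. We have $v\in V'$ because $s$ acts non-trivially on $V'$. Finally, $\widetilde A^jv$ is a combination of $\rho,\rho',\alpha_0,\dots,\alpha_j$ in which $\alpha_j$ has coefficient $1$ or $\bar\eps$. This gives the last claim.
\end{proof}

\section{Theta series of negative weight}\label{sec:theta}

\subsection{Transformation rules}

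For $t+\bar t=|w|^2$ define an operator on entire functions on $W$ by
\[
E(w,t)\Theta(z)=e^{-\kappa(\la z,w\ra+t)}\,\Theta(z+w).
\]
It translates the function $|\Theta(z)|e^{-\kappa|z|^2/2}$ by $w$, and
\begin{equation}\label{eq:heis}
E(w,t)E(w',t')=E(w+w',\,t+t'+\la w,w'\ra).
\end{equation}

Fix a finite-dimensional space of entire functions $\Theta$ for which $|\Theta(z)|e^{-\kappa|z|^2/2}$ is bounded. For fractional ideals $\fb\subset\fa$ let $\cF(\fa,\fb)$ be the set of maps $x\mapsto f_x$ from $K$ to this space which are supported on $\fa$ and periodic modulo $\fb$. The Fourier transform of $f$ is supported on $\bar\fb^{-1}$, where it is given by
\[
\hat f_y=\frac1{\mathrm N\fb}\sum_{x\in\fa/\fb}e^{\kappa(\bar yx-y\bar x)}f_x .
\]
It is an isometry $\cF(\fa,\fb)\to\cF(\bar\fb^{-1},\bar\fa^{-1})$ for the norms $\|f\|^2=(\mathrm N\fb)^{-1}\sum_{x\in\fa/\fb}\|f_x\|^2$. For $k\in\Z$ put
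\begin{equation}\label{eq:series}
g_f(\xi,z,\eta)=\xi^{-k}\sum_{x\in K^\times}x^{k-1}f_x(xz/\xi)\,e^{-\kappa|x|^2\eta/\xi}.
\end{equation}
The series converges locally uniformly on $\Omega$ and has weight $k$.

\begin{lemma}\label{lem:rules}
\begin{enumerate}
\item $g_f\circ\Delta(u,U)=u^{-k}g_{f'}$, where $f'_x=f_x\circ\bar uU$.
\item $g_f\circ T(w,t)=g_{f'}$, where $f'_x=E(xw,|x|^2t)f_x$.
\item If all $f_x$ vanish to order at least $2-k$ at the origin, then $g_f\circ J=g_{\hat f}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first two rules follow by substitution. For $\re u>0$ and $l\geq1$ we have
\[
\frac\kappa\pi\int_\C x^{l-1}e^{-\kappa u|x|^2}e^{\kappa(y\bar x-\bar yx)}\,d^2x=u^{-l}y^{l-1}e^{-\kappa|y|^2/u}.
\]
The lattice $\cO$ has covolume $\pi/\kappa$ and is self-dual for this pairing. Let $f_{x,p}$ be the homogeneous part of degree $p$ of $f_x$, and put $l=k+p$. By assumption only $l\geq2$ occurs. So the terms at the origin vanish on both sides of the Poisson summation formula, and we get
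\[
\eta^{-l}\sum_{x\neq0}x^{l-1}f_{x,p}(z)e^{-\kappa|x|^2\xi/\eta}=\xi^{-l}\sum_{y\neq0}y^{l-1}\hat f_{y,p}(z)e^{-\kappa|y|^2\eta/\xi}.
\]
Now sum over $p$. The double series converge absolutely on $\Omega$ by Cauchy's estimates.
\end{proof}

For $\beta\in\Lambda$ with $|\beta|^2=N$ write $E_\beta(x)=E(x\beta,|x|^2\gamma)$. From \eqref{eq:one} and \eqref{eq:heis} we obtain
\begin{equation}\label{eq:add}
E_\beta(x)E_\beta(x')=E_\beta(x+x')\qquad\text{if }\gamma\bar xx'\in\cO .
\end{equation}
Put $q=(1-\eps)/\gamma$, $\fp=\cO+q\cO$ and $\fq=\cO\cap q\cO$. These ideals are stable under conjugation, and $\gamma\fp\fq=(1-\eps)\cO$. They are principal, since either $\cO$ is a principal ideal domain or $q=2$.

Let $\cT$ be the space of entire functions fixed by all $E_\beta(x)$ with $x\in\fq$. Its elements are quasi-periodic for $\fq\Lambda$ with prescribed factors, so $\cT$ has finite dimension. We give it the norm $\int_{W/\fq\Lambda}|\Theta|^2e^{-\kappa|z|^2}$. Let $\cT_m\subset\cT$ consist of the functions which vanish to order at least $m$ at all points of $\fp\Lambda$.

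\begin{proposition}\label{prop:auto}
Let $k+m\geq2$, and let $f\in\cF\big(\frac{\fp}{1-\eps},\frac{\fq}{1-\eps}\big)$ have values in $\cT_m$. Then $g_f$ is automorphic for $\widetilde H$.
\end{proposition}

\begin{proof}
The isometries of $\Lambda$ act unitarily on $\cT_m$. So does $E_\beta(x)$ for $x\in\fp$: it commutes with the operators defining $\cT$, because $\fp\fq\la\Lambda,\Lambda\ra\subset\cO$. By \eqref{eq:add} its action depends only on $x$ modulo $\fq$. The same holds for $E'_\beta(x)=E(x\beta,|x|^2\bar\gamma)$, which agrees with $E_\beta(x)$ for $x\in\cO$.

Let $\cF_A$ be the space of all $f$ as in the statement. The Fourier transform exchanges it with $\cF_B=\cF(\gamma\fp,\gamma\fq)$. The factor $T$ of $\widetilde A$ acts on $f_x$ by $E_\alpha((\bar\eps-1)x)$, so it preserves $\cF_A$. The factor $T$ of $\widetilde B$ acts by $E'_\alpha(-x/\bar\gamma)$, so it preserves $\cF_B$. By Lemma \ref{lem:rules}, both $\widetilde A$ and $\widetilde B$ act on $\{g_f:f\in\cF_A\}$ through unitary operators on $\cF_A$. The quotient norm is therefore invariant.
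\end{proof}

\subsection{Theta functions with a zero of high order}

Let $L\subset W$ be an $\cO$-lattice with $\la L,L\ra\subset\cO$. A \emph{theta function} for $L$ with semi-character $\psi$ is an entire function on the span of $L$ with $E(w,|w|^2/2)\Theta=\psi(w)\Theta$ for all $w\in L$. We recall the following facts from \cite{Mu}. The semi-characters form a torsor under $\operatorname{Hom}(L,U(1))$. For each of them the theta functions are the sections of an ample line bundle on the torus of $L$. They form a space of dimension $[L^\vee:L]^{1/2}$, and the higher cohomology vanishes. Since $\eps-1$ is surjective on $\operatorname{Hom}(L,U(1))$, there is always an $\eps$-invariant semi-character. If $D=3$, then $(-1)^{|w|^2}$ is a semi-character which is invariant under all isometries.

\begin{lemma}\label{lem:zero}
Let $h$ be an isometry of $L$ which fixes a semi-character. Suppose that $L$ is not unimodular or that $\det(1-h)\neq1$. Then some non-zero theta function with $h$-invariant semi-character vanishes at the origin.
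\end{lemma}

\begin{proof}
If $L$ is not unimodular, there are two independent theta functions, and the claim is clear. Otherwise let $\Theta$ span the theta functions for an $h$-invariant semi-character. If $\Theta$ vanishes at a fixed point $w$ of $h$ on the torus, we take $E(w,|w|^2/2)\Theta$.

Suppose that it vanishes at no fixed point. Since its divisor is ample, the fixed locus is finite, of cardinality $|\det(1-h)|^2$. Lift $h$ to the line bundle so that it fixes $\Theta$. Then it acts trivially on the fibres over the fixed points. The holomorphic Lefschetz formula \cite{AB} gives $1=|\det(1-h)|^2/\det(1-h)$. So $\det(1-h)=1$, a contradiction.
\end{proof}

\begin{proposition}\label{prop:order}
We have $\cT_m\neq0$ for some $m\geq r/8$, except possibly in the following case:
\begin{equation}\label{eq:exc}
D=3,\quad\eps\text{ has order }6,\quad\lambda=-1,\quad\Lambda_0\text{ is unimodular of rank }6.
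\end{equation}
\end{proposition}

\begin{proof}
We take a product of $d$ theta functions, one for each block. On a theta function for $\Lambda$ with semi-character $\psi$, the operator $E_\beta(x)$ with $x\in\cO$ acts by the scalar
\[
e(x)=\psi(x\beta)\,e^{-i\kappa|x|^2\im\gamma}.
\]
By \eqref{eq:add} this is a character of $\cO$. We distinguish three cases.

\emph{Case 1: $\gamma$ is a unit.} Then $\fp=\cO$ and $\fq=(1-\eps)\cO$. If $\psi$ is $\eps$-invariant, then $e(\eps x)=e(x)$, so $e$ is trivial on $\fq$. Thus it suffices to find a theta function for $\Lambda_0$ with $\eps$-invariant semi-character and a zero of order at least $r_0/8$ at the origin.

If $r_0\geq9$, we use Lemma \ref{lem:blocks} and restrict $\prod_{i=1}^M\vartheta(z_i)$. Here $\vartheta$ is the theta function for $\cO$ which vanishes at $0$. It is unique up to a scalar, so its semi-character is $\mu_K$-invariant. If $r_0\leq8$, we apply Lemma \ref{lem:zero} with $h=\eps$. This fails only if $\Lambda_0$ is unimodular and $(1-\eps)^{r_0}=1$, which is the case \eqref{eq:exc}.

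\emph{Case 2: $\lambda$ has order $4$.} Then $\gamma=1\pm i$ and $\fp=\cO$. As $\la\Lambda,\Lambda\ra\subset\gamma\cO$, the function $\psi(w)=(-1)^{|w|^2/2}$ is a semi-character, and it gives $e=1$. The block $\Lambda_0$ is not unimodular, so one of its theta functions for $\psi$ vanishes at the origin.

\emph{Case 3: $\lambda$ has order $3$.} Take $\psi(w)=(-1)^{|w|^2}$. Again $e=1$. We have $\fp\subset\gamma^{-1}\cO$, and we need a theta function which vanishes on $\gamma^{-1}\Lambda_0$. These points are the $3^{r_0}$ fixed points of $\omega=e^{2\pi i/3}$ on the torus. At such a point $|z|^2$ is an integer, and the functional equation for $w=(\omega-1)z$ gives $\Theta(\omega z)=\Theta(z)$. By the Lefschetz formula, the map $\Theta\mapsto\Theta\circ\omega$ has trace $3^{r_0}(1-\omega)^{-r_0}$. This is not a positive real number, because $r_0\leq4$. So $\Theta\circ\omega-\Theta$ is non-zero for some $\Theta$, and it vanishes where required.
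\end{proof}

\subsection{The automorphic function}

The case \eqref{eq:exc} includes the Coxeter--Todd lattice. We treat it by using only one of the two cusps. In the next statement $g_{\Theta,\fa}$ denotes the series \eqref{eq:series} with $f_x=\Theta$ for $x\in\fa$ and $f_x=0$ otherwise.

\begin{theorem}\label{thm:cert}
After exchanging $P$ and $Q$ if necessary, there are an ideal $\fa\in\{\fp/(1-\eps),\cO\}$, an element $T_1\in\{1,T(\alpha,\gamma)\}$ and an entire function $\Theta\neq0$ with the following properties.
\begin{enumerate}
\item The order $m$ of $\Theta$ at the origin is at least $r/8$.
\item For $k=1+|\mu_K|-m$, the function $g_{\Theta,\fa}$ is non-zero and automorphic for $T_1^{-1}\widetilde HT_1$.
\item $\Theta$ is an eigenvector of $E_{\alpha_j}(x)$ for all $j$ and all $x\in\fq$. The eigenvalue, as a function of $(j,x)$, belongs to a finite set which depends only on $K$.
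\end{enumerate}
\end{theorem}

\begin{proof}
We begin with the non-vanishing. For this value of $k$, the series does not change if we replace $\Theta$ by
\begin{equation}\label{eq:avg}
\Theta^*(z)=|\mu_K|^{-1}\sum_{u\in\mu_K}u^{-m}\Theta(uz).
\end{equation}
This function has the same leading term at the origin as $\Theta$. The terms of the series belonging to the generators of $\fa$ are then equal and non-zero, and they dominate as $\re(\eta/\xi)\to\infty$.

Suppose that \eqref{eq:exc} does not hold. Let $m$ be maximal with $\cT_m\neq0$. Some $\Theta\in\cT_m$ has order exactly $m$ at a point of $\fp\Lambda$, and we move this point to the origin with operators $E_\beta(x)$, $x\in\fp$. Take $\fa=\fp/(1-\eps)$ and $T_1=1$. Propositions \ref{prop:auto} and \ref{prop:order} give the claim, with all eigenvalues in 3.\ equal to $1$.

Now assume \eqref{eq:exc}, so that $\gamma=1$. On $\Lambda_0$ we have $B_0^d=A_0^ds_0$. Since the rank is $6$, the restrictions of $(\bar bA_0)^d$ and $(\bar aB_0)^d$ to $\Lambda_0$ have opposite determinants. A unitary map $h_0$ in even dimension satisfies $\overline{\det(1-h_0)}=\det(1-h_0)/\det h_0$, so $\det(1-h_0)=1$ implies $\det h_0=1$. After exchanging $P$ and $Q$, we may therefore assume that $h=\bar bA_0$ satisfies $\det(1-h^d|\Lambda_0)\neq1$.

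Lemma \ref{lem:zero} gives a theta function $\Theta_0$ for $\Lambda_0$ which vanishes at the origin and has an $h^d$-invariant semi-character $\psi_0$. There are finitely many isomorphism classes of triples $(\Lambda_0,\alpha,h^d)$, and we make one choice for each. With $z_i$ the component of $z$ in the $i$-th block, put
\[
\Theta(z)=\prod_{i=0}^{d-1}\Theta_0(h^{-i}z_i).
\]
Its order at the origin is at least $d=r/6$, and its semi-character $\psi$ is $h$-invariant. As $\Lambda$ is unimodular, $\Theta$ is an eigenvector of $h$. The eigenvalue in 3.\ is $\psi_0(xb^j\alpha)$.

Take $\fa=\cO$ and $T_1=T(\alpha,1)$, and put $\beta=\bar\eps\alpha$. We have $v=T_1(\rho'-\eps\rho)$, and direct multiplication gives
\[
T_1^{-1}sT_1=\Delta(\eps,1)\,T(0,\bar\eps-\eps)\,J,\qquad
T_1^{-1}\widetilde AT_1=\Delta(a,A_0)\,T(-h^{-1}\beta,1)\,T(\beta,2\eps).
\]
We apply Lemma \ref{lem:rules} to the six functions $g_{\Theta\circ u,\cO}$, $u\in\mu_K$. They are fixed by $J$, since the characteristic function of $\cO$ is its own Fourier transform. They are fixed by $T(0,\bar\eps-\eps)$ by \eqref{eq:one}. The product $T(-h^{-1}\beta,1)T(\beta,2\eps)$ multiplies the term of $x\in\cO$ by
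\[
\psi(uxh^{-1}\beta)^{-1}\,\psi(ux\beta)\,e^{-\kappa|x|^2(\eps-\bar\eps)}=1.
\]
Finally, the two maps $\Delta$ permute the six functions up to roots of unity, because $\bar aA_0=\eps h$. So $T_1^{-1}\widetilde HT_1$ acts on their span through a finite group.
\end{proof}

\section{Restriction to the hypergeometric summand}\label{sec:main}

If $V''=0$, Theorem \ref{thm:cert} settles the matter as soon as its weight is negative. In general we have to bound the order of vanishing of $g_{\Theta,\fa}$ along $V'$. We do this at a point which lies in a subspace of bounded dimension.

\subsection{Two lemmas}

\begin{lemma}\label{lem:vanish}
Suppose that $H(P,Q)$ is a lattice. Then every automorphic function for $\widetilde H$ of weight $k<0$ vanishes to order at least $-k$ along $\Omega\cap V'$.
\end{lemma}

\begin{proof}
Choose an orthonormal basis of the span of the translates, and expand it in powers of the $V''$-component. The part of degree $j$ is a holomorphic map $G_j$ from $\Omega\cap V'$ to a positive definite Hermitian space. It is homogeneous of degree $e=-k-j$, and its norm is invariant. Let $e>0$. Then $\|G_j(Z)\|^2/|\la Z,Z\ra|^e$ is an invariant function on the ball of $V'$. In affine coordinates it equals $\|G_j\|^2(1-|z|^2)^{-e}$. So it is plurisubharmonic, and strictly so where it is non-zero.

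Our lattice has finite index in an integral unitary group. By Baily and Borel \cite{BB}, the quotient of the ball by a torsion-free subgroup of finite index is a projective variety with finitely many points removed. As $n\geq2$, each of its points lies on a compact curve. Our function is constant on such a curve, hence zero.
\end{proof}

\begin{lemma}\label{lem:negative}
Consider an infinite sequence of pairs of the form \eqref{eq:split} with fixed $K,a,b,\gamma$. After passing to a subsequence, there is an integer $j_0$ such that the Gram matrix of $\alpha_0,\dots,\alpha_{j_0}$ is constant and a fixed linear combination $Z_0$ of $v,\widetilde Av,\dots,\widetilde A^{j_0}v$ is negative.
\end{lemma}

\begin{proof}
The numbers $\la\alpha_j,\alpha\ra\in\cO$ are bounded by $N$. By a diagonal argument we may assume that each of them is eventually constant. Let $\Phi(t)$ be the coefficientwise limit of \eqref{eq:det}. The analogue of \eqref{eq:det} for $\widetilde B=\widetilde As$ shows that $\bar\eps\gamma+\sum_{j\geq1}\la\widetilde A^jv,v\ra t^j$ has the limit
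\[
\Psi(t)=\bar\eps\Big(\frac{1-bt}{1-at}\Big)^2\Phi(t).
\]
Note that $|\alpha|^2=2\re\Phi(0)$ and $\la v,v\ra=2\re\Psi(0)$.

By the Carath\'eodory--Toeplitz theorem, a power series has non-negative real part on the unit disc exactly when its Toeplitz matrices are positive semi-definite. For $\Phi$ these are limits of Gram matrices of the $\alpha_j$, so $\re\Phi>0$. The map $(1-bt)/(1-at)$ sends the disc onto a half-plane bounded by $\R\sqrt\eps$. Hence $\Psi=-\Phi$ at some point of the disc. So some Toeplitz matrix of $\Psi$ is not positive semi-definite. It is eventually the Gram matrix of $v,\dots,\widetilde A^{j_0}v$.
\end{proof}

\subsection{Statement and proof of the main theorem}

\begin{theorem}\label{thm:main}
There are only finitely many hyperbolic pairs $(P,Q)$, over all imaginary quadratic fields and of all degrees $n+1$, for which $H(P,Q)$ is a lattice in $U(n,1)$.
\end{theorem}

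\begin{proof}
Suppose that there are infinitely many. By Lemma \ref{lem:terms} and Proposition \ref{prop:split} there is a sequence of such pairs of the form \eqref{eq:split}, over a fixed field $K$, with $r\to\infty$. Choose $\Theta,\fa,T_1,m,k$ as in Theorem \ref{thm:cert} and put $g=g_{\Theta,\fa}$. Then $k\to-\infty$. We may assume that $a,b,\gamma,\fa$, the choice of $T_1$ and the eigenvalues in part 3 of that theorem are constant, and that Lemma \ref{lem:negative} applies.

Let $W_1$ be the span of $\alpha_0,\dots,\alpha_{j_0}$, and put $V_1=\C\rho'\oplus W_1\oplus\C\rho$. The constant Gram matrix identifies these spaces for all members of the sequence. The map $T_1$ preserves $V_1$, and $Z_1=T_1^{-1}Z_0$ is a fixed negative vector of $V_1$. By Proposition \ref{prop:model},
\begin{equation}\label{eq:trans}
Z_1\in T_1^{-1}V'\qquad\text{and}\qquad V=T_1^{-1}V'+V_1 .
\end{equation}

Let $m_1\leq m$ be the order of vanishing along $W_1$ of the function $\Theta^*$ in \eqref{eq:avg}. Choose $y\in W$ orthogonal to $W_1$ such that $\Theta_1=(\partial_y^{m_1}\Theta^*)|_{W_1}$ is non-zero. For $0\leq j\leq j_0$, the operators $E_{\alpha_j}(x)$ commute with $\partial_y$. So $\Theta_1$ is a sum of functions which are quasi-periodic, with fixed factors, for a fixed lattice in $W_1$. Thus $\Theta_1$ lies in a fixed space of finite dimension.

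In a finite-dimensional space of holomorphic functions on a connected domain, the non-zero elements have bounded order at any given point. Since $\Theta_1$ vanishes to order at least $m-m_1$ at the origin, $m-m_1$ is bounded. So we may assume that $k_1=k+m_1$ is constant.

The function $g$ vanishes to order $m_1$ along $\Omega\cap V_1$, and
\[
g_1=(\partial_y^{m_1}g)|_{V_1}=\xi^{-k_1}\sum_{0\neq x\in\fa}x^{k_1-1}\Theta_1(xz/\xi)\,e^{-\kappa|x|^2\eta/\xi}.
\]
The terms belonging to the generators of $\fa$ are equal, so $g_1\neq0$. Moreover $g_1$ lies in a fixed space of finite dimension. Hence the order of $g_1$ at $Z_1$ is bounded.

On the other hand, $g$ vanishes to order at least $-k$ along $\Omega\cap T_1^{-1}V'$ by Lemma \ref{lem:vanish}. The function $g_1$ depends only on the class of $y$ modulo $V_1$. By \eqref{eq:trans} we can therefore replace $y$ by a vector of $T_1^{-1}V'$. Differentiation in such a direction does not lower the order of vanishing along $T_1^{-1}V'$. So $g_1$ has order at least $-k$ at $Z_1$. This contradicts $k\to-\infty$.
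\end{proof}

\end{document}
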